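# The linear Shafarevich conjecture in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact Kähler manifold, or a normal projective variety, has holomorphically convex universal covering if its fundamental group is linear over a field of positive characteristic. This was known for projective varieties of Γ-dimension at most two. For compact Kähler manifolds we deduce the same statement for groups linear over any commutative ring. We first show that every obstruction to the holomorphic convexity of a linear covering in characteristic $p$ comes from an abelian covering. We then remove these obstructions using the Galois action on the étale fundamental group and Faltings' theorem.

## 1. Introduction

Throughout, a *variety* is an irreducible reduced compact complex space, and a *Kähler manifold* is compact and connected. For a homomorphism $\rho$ defined on $\pi_1(X)$, put $X_\rho=\widetilde X/\ker\rho$. Given $f:Y\to X$, we also write $\rho$ for $\rho\circ f_*$. We call $\rho$ *convex* on $X$ if $X_\rho$ is holomorphically convex.

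### Previous results

Shafarevich asked whether the universal covering of a projective manifold is holomorphically convex. The answer is positive when the fundamental group is linear over $\mathbb C$. Following Katzarkov–Ramachandran [KR] and Eyssidieux [Ey], this was proved by Eyssidieux–Katzarkov–Pantev–Ramachandran [EKPR], and for Kähler manifolds by Campana–Claudon–Eyssidieux [CCE]. For singular and quasi-projective varieties, see [DYK, BBT]. For intermediate coverings of surfaces, see [KR, Liu, LC]. The survey [De] also announces a linear Shafarevich theorem for normal Kähler varieties; we have not seen that manuscript.

In characteristic $p$, the best result we know is due to Deng and Yamanoi [DY, Theorems A and B]. They construct the Shafarevich morphism of every representation. They prove that $\widetilde X$ is holomorphically convex when $X$ is normal and projective, the representation is faithful, and **the Γ-dimension of $X$ is at most two**, for example when $X$ is a surface. They mention an extension to all normal projective varieties as future work. To our knowledge it has not appeared.

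### New results

Let $H_{N,p}\subset\pi_1(X)$ be the intersection of the kernels of all representations $\pi_1(X)\to \mathrm{GL}_N(K)$, where $K$ runs over the fields of characteristic $p>0$.

**Theorem A.** *Let $X$ be a normal projective variety, or more generally a normal Moishezon variety, of any dimension. Then $\widetilde X/H_{N,p}$ is holomorphically convex for all $N$ and $p$.*

**Theorem B.** *Let $X$ be a normal variety bimeromorphic to a Kähler manifold, and let $\rho:\pi_1(X)\to\mathrm{GL}_N(K)$ with $\operatorname{char}K>0$. There is a normal subgroup $H$ of $\pi_1(X)$, contained in $\ker\rho$, such that $\pi_1(X)/H$ is residually finite and $\widetilde X/H$ is holomorphically convex. In particular, if $\ker\rho$ is finite, then $\widetilde X$ is holomorphically convex.*

**Theorem C.** *If $X$ is a Kähler manifold, the conclusions of Theorem B hold for every representation $\rho:\pi_1(X)\to\mathrm{GL}_N(R)$ over any commutative ring $R$.*

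One cannot always take $H=\ker\rho$. Cousin's examples are $\mathbb Z$-coverings of complex tori with no nonconstant holomorphic functions, and $\mathbb Z\subset\mathrm{GL}_1(\mathbb F_p(t))$. The next theorem shows that abelian coverings account for every such failure.

**Theorem D.** *Let $X$ be a Kähler manifold and let $\rho:\pi_1(X)\to\mathrm{GL}_N(K)$ with $\operatorname{char}K>0$. The following are equivalent.*

1. *$X_\rho$ is holomorphically convex.*
2. *$Y_\rho$ is holomorphically convex whenever $Y$ is a Kähler manifold, $Y\to X$ is holomorphic and generically finite onto its image, and $\rho(\pi_1Y)$ is free abelian.*

### Method

Our argument resembles the one that Liu [Liu] uses for nilpotent coverings of surfaces. He passes to an intermediate covering, builds an exhaustion from squares of pluriharmonic functions, and studies where its Levi form degenerates. The only obstruction is an abelian covering of Cousin type. We work in every dimension, taking the pluriharmonic functions to be local coordinates of harmonic maps to buildings.

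The spectral covering in §4 comes from [Kat, Zuo, Ey], and its use in characteristic $p$ from [DY]. The study of a minimal degenerate subvariety follows [Ey]. It rests on a variant of the Lefschetz theorems of Simpson [Si] and Eyssidieux, which we prove in §3.

In characteristic zero, abelian obstructions are removed by Simpson's theory of absolute constructible sets. In §6 we replace that theory by a Galois argument. Faltings' theorem was used in a related way, for rank one local systems, by Esnault and Kerz [EK]. The passage from projective to Kähler varieties in §7 is modelled on [Zuo, CCE].

## 2. Preliminaries

We use the following standard facts; "psh" means plurisubharmonic.

**(F1)** A finitely generated linear group over a commutative ring is residually finite. A finitely generated torsion linear group over a field is finite. See [We].

**(F2)** Let $g:V\to Z$ be holomorphic, with $V$ normal, and suppose the connected components of the fibres are compact. Then $g$ has a canonical Stein factorization $V\to M\to Z$. Here $M$ is normal, the first map is proper and surjective with connected fibres, and the second has discrete fibres [Car].

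**(F3)** Unramified coverings of Stein spaces are Stein [St], as are spaces finite over Stein spaces. A space with a continuous strictly psh exhaustion is Stein [Na, FN]. So is a holomorphically convex space without compact subvarieties of positive dimension.

**(F4)** A continuous function on a normal space that is psh outside a nowhere dense analytic subset is psh [Dem, §1; FN].

**(F5)** A variety finite over a Kähler manifold has a Kähler resolution. Subvarieties, products, finite quotients and finite covers of Moishezon varieties are Moishezon. A Moishezon Kähler manifold is projective.

**Lemma 2.1.** *Let $f:Y\to X$ be a holomorphic map of normal varieties.*

(a) *If $\rho$ is convex on $X$, it is convex on $Y$. The converse holds if $f$ is surjective.*

(b) *If $\rho_1$ and $\rho_2$ are convex on $X$, so is $(\rho_1,\rho_2)$.*

*Proof.* The space $Y_\rho$ is a component of $Y\times_XX_\rho$, so it is proper over $X_\rho$. This gives the first assertion.

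If $f$ is surjective, so is $Y_\rho\to X_\rho$, because its image is analytic of full dimension. By Stein factorization and normality, each $h\in\mathcal O(Y_\rho)$ satisfies a monic equation over $\mathcal O(X_\rho)$. Given a sequence in $X_\rho$ without accumulation point, lift it and choose $h$ unbounded on the lift. Some coefficient of the equation is then unbounded on the original sequence.

For (b), note that $X_{(\rho_1,\rho_2)}$ is a closed subspace of $X_{\rho_1}\times X_{\rho_2}$. ∎

**Lemma 2.2.** *Let $X$ be a normal variety and let $\rho$ have residually finite image $D$. Let $g:X_\rho\to Z$ be holomorphic, and suppose the connected components of its fibres are compact and are permuted by $D$. Let $X_\rho\to M\to Z$ be the Stein factorization. Then some normal subgroup $D_0\subset D$ of finite index acts freely and properly discontinuously on $M$.*

*Consequently $T=M/D_0$ is a normal variety. On the finite étale cover $X_\rho/D_0$ of $X$, the representation $\rho$ factors through $\pi_1(T)$, and $T_\rho=M$. If $g$ is $D$-invariant, then $T\to Z$ is finite.*

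*Proof.* The map $X_\rho\to M$ is proper, surjective and equivariant. Hence $D$ acts properly discontinuously and cocompactly on $M$. Choose a compact set $C\subset M$ meeting every orbit, and choose $D_0$ disjoint from the finite set $\{d\ne1:dC\cap C\neq\emptyset\}$. Then $D_0$ acts freely, and the other assertions follow. ∎

**Lemma 2.3.** *Let $X$ be a normal variety, and let $\tau$ and $\rho$ have residually finite images. If $\tau$ is convex and $\Delta=\rho(\ker\tau)$ is locally finite, then $(\tau,\rho)$ is convex.*

*Proof.* Put $V=X_{(\tau,\rho)}$, so that $V/\Delta=X_\tau$. Let $X_\tau\to Z$ be the Remmert reduction. Its fibres are compact and connected, so their fundamental groups are finitely generated and have finite image in $\Delta$. Thus Lemma 2.2 applies to $V\to Z$.

Put $\Delta_0=\Delta\cap D_0$. The map $V/\Delta_0\to Z$ is proper, so $M/\Delta_0\to Z$ is finite. By (F3), $M/\Delta_0$ and $M$ are Stein. Since $V\to M$ is proper, $V$ is holomorphically convex. ∎

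## 3. A connectedness theorem

**Proposition 3.1.** *Let $T$ be a normal variety of dimension $n$, and let $r<n$. Let $F:\widetilde T\to\mathbb C^r$ be holomorphic, with*
$$F(\gamma x)=F(x)+\ell(\gamma)$$
*for a homomorphism $\ell:\pi_1(T)\to\mathbb C^r$. Let $\Sigma$ be the set of points where $\widetilde T$ is singular or $F$ is not a submersion. If $\Sigma$ meets every fibre in a discrete set, then $F$ is open and surjective and has connected fibres.*

*Proof.* Put $k=n-r$. Every irreducible component of a fibre has dimension at least $k\geq1$. It is therefore not contained in $\Sigma$, and has dimension exactly $k$.

**Step 1. Every point $x$ has a neighbourhood $U$ on which $F$ is open with connected fibres.**

Assume $F(x)=0$. Choose local functions $z=(z_1,\dots,z_k)$ such that $x$ is isolated in $\{F=z=0\}$. Then $g=(F,z)$ is a finite open map from a neighbourhood $U$ of $x$ onto a neighbourhood of $0\in\mathbb C^n$, with $g^{-1}(0)=\{x\}$.

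At a point of $F^{-1}(0)\setminus\Sigma$, the map $g$ is a local isomorphism exactly when $z|_{F^{-1}(0)}$ is. The latter is a finite map between spaces of dimension $k$, so it is generically a local isomorphism. Hence the branch locus of $g$ does not contain the germ of $\{0\}\times\mathbb C^k$.

Make a linear change of $z$, apply Weierstrass preparation, and shrink. We obtain
$$g:U\longrightarrow B\times\mathbb D,\qquad B=B_1\times B_2\subset\mathbb C^r\times\mathbb C^{k-1},$$
where $B$ is a polydisc and $\mathbb D$ is the unit disc. The branch locus lies in $\{w=0\}$, where $w$ is a reduced Weierstrass polynomial in $z_k$ whose roots satisfy $|z_k|<1/2$. Every component of $U$ contains $x$, so $U$ is connected.

Let $g':U\to B$ be the projection, with fibres $U_b$. It has a section, obtained by lifting $B\times\{3/4\}$.

Let $B^\circ\subset B$ be the complement of the discriminant of $w$, and put $U^\circ=g'^{-1}(B^\circ)\setminus\{w\circ g=0\}$. This set is connected because $U$ is normal. It is an unramified covering of a bundle of punctured discs over $B^\circ$, so it is a fibre bundle over $B^\circ$. A bundle with connected total space and a section has connected fibres. For $b\in B^\circ$, the set $U^\circ\cap U_b$ has finite complement in $U_b$, which has no isolated points. So $U_b$ is connected for $b\in B^\circ$.

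Now let $C=U\cap\{|z_k|\le3/4\}$. For every $b\in B$, the fibre $C_b$ is a deformation retract of $U_b$. The map $C\to B$ is proper and open, so the set of $b$ with $C_b$ disconnected is open. This set misses the dense set $B^\circ$ and is therefore empty.

Thus every $U_b$ is connected. A fibre of $F|_U$ has the form $g'^{-1}(\{b_1\}\times B_2)$. It is connected, since $g'$ has connected fibres and a section. Finally, $F|_U$ is open because $g$ is.

**Step 2. Globalization.**

Choose an invariant metric $d$ inducing the topology of $\widetilde T$. By cocompactness and Step 1, there are $\delta,\varepsilon>0$ such that:

- two points of a fibre at distance less than $3\delta$ lie in the same connected component of that fibre;
- $F(B(x,\delta))\supset B(F(x),\varepsilon)$ for every $x$.

The second property gives surjectivity.

Suppose $|b-b'|<\varepsilon$. For $x\in F^{-1}(b)$, choose $x'\in F^{-1}(b')$ with $d(x,x')<\delta$. By the first property, the component of $x'$ is independent of the choice and is locally constant in $x$. We obtain maps
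$$t_{b,b'}:\pi_0(F^{-1}(b))\to\pi_0(F^{-1}(b')).$$
The same property gives $t_{b,b}=\mathrm{id}$, and $t_{b',b''}\circ t_{b,b'}=t_{b,b''}$ whenever the three points are pairwise within distance $\varepsilon$.

These maps make the set of components of fibres into a covering space of $\mathbb C^r$. The connected space $\widetilde T$ maps continuously onto it. So this covering is connected, and has one sheet. ∎

## 4. Harmonic maps

In this section $X$ is a Kähler manifold, and $\rho$ has image $D\subset\mathrm{GL}_N(K)$ with $\operatorname{char}K=p>0$. Let $\mathcal R$ be the set of irreducible representations $\sigma:D\to\mathrm{GL}_n(\overline{\mathbb F_p(t)})$, for all $n$. We also regard them as representations of $\pi_1(X)$.

**Lemma 4.1.** *If $d\in D$ has infinite order, then $\sigma(d)$ has infinite order for some $\sigma\in\mathcal R$.*

*Proof.* Some coefficient $c$ of the characteristic polynomial of $d$ is transcendental over $\mathbb F_p$. Otherwise a power of $d$ would be unipotent, and hence of finite order.

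Choose a finitely generated $\mathbb F_p$-algebra $R\subset K$ with $D\subset\mathrm{GL}_N(R)$. The Nullstellensatz for $R\otimes_{\mathbb F_p[c]}\mathbb F_p(c)$ gives a homomorphism $R\to\overline{\mathbb F_p(t)}$ sending $c$ to $t$. In some irreducible constituent of the resulting representation, $d$ has an eigenvalue that is not a root of unity. ∎

### The maps $u_\sigma$

Let $\sigma\in\mathcal R$. Its image lies in $\mathrm{GL}_n(\mathcal O_{k,S})$ for some global function field $k$ and some nonempty finite set of places $S$. Let $\mathcal B_\sigma$ be the product over $v\in S$ of the extended Bruhat–Tits buildings of $\mathrm{GL}_n(k_v)$.

This is a CAT(0) space. Its apartments are Euclidean spaces $\mathbb R^m$, and changes of apartment coordinates are permutations followed by translations. The group $\sigma(D)$ is discrete in $\prod_{v\in S}\mathrm{GL}_n(k_v)$. It therefore acts *properly*: only finitely many of its elements move a given point by at most a given distance.

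We use two results on harmonic maps to locally finite Euclidean buildings. Neither depends on the characteristic.

- An action of $\pi_1(X)$ without a fixed point at infinity admits an equivariant, locally Lipschitz harmonic map ([GS, §7]; [KS, Theorems 2.1.3 and 2.2.1, Remark 2.1.5]).
- Outside a closed set of Hausdorff codimension at least two, such a map locally takes values in an apartment, and its coordinates are pluriharmonic [GS, §§6–7].

Each extended building is the product of the building of $\mathrm{PGL}_n(k_v)$ and a line. On the first factor there is no fixed point at infinity, because $\sigma$ is irreducible over $k_v$. On the line the action is by translations, and we use a primitive of a harmonic one-form. We obtain an equivariant, locally Lipschitz map
$$u_\sigma:X_\rho\to\mathcal B_\sigma .$$
It has local pluriharmonic coordinates $u_1,\dots,u_m$ away from a closed set $\Xi\subset X$ of Hausdorff codimension at least two.

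There are cut-off functions that vanish near $\Xi$, tend to $1$ almost everywhere, and have gradients tending to $0$ in $L^1$. Hence bounded holomorphic functions extend across $\Xi$, and a locally Lipschitz function that is psh off $\Xi$ is psh.

In particular, the elementary symmetric functions of the bounded forms $2\partial u_1,\dots,2\partial u_m$ extend to sections $e_j\in H^0(X,\operatorname{Sym}^j\Omega^1_X)$. Let $\mathcal N_\sigma\subset TX$ be their common zero set. It is a closed analytic cone.

**Lemma 4.2.** *Let $h:Z\to X_\rho$ be a holomorphic map from a reduced complex space. If the image of $TZ_{\rm reg}$ in $TX$ lies in $\mathcal N_\sigma$, then $u_\sigma\circ h$ is locally constant.*

*Proof.* For $\xi\in TX$, let $\|\xi\|^2$ be the sum of the squared moduli of the roots of
$$y^m-e_1(\xi)y^{m-1}+\dots+(-1)^me_m(\xi).$$
This is continuous in $\xi$ and vanishes on $\mathcal N_\sigma$. For a $C^1$ path $c$ avoiding $\Xi$,
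$$d\bigl(u_\sigma(c(0)),u_\sigma(c(1))\bigr)\le\int_0^1\|c'(t)\|\,dt.$$
In a coordinate chart, almost every small translate of a given path avoids $\Xi$. By continuity the inequality holds for all paths. So $u_\sigma\circ h$ is constant on the regular part of each irreducible component of $Z$, and the lemma follows by continuity. ∎

### A model finite over a torus

**Proposition 4.3.** *There are normal varieties $X'$ and $T$, a compact complex torus $A$, and holomorphic maps*
$$X\xleftarrow{\ \nu\ }X'\xrightarrow{\ s\ }T\xrightarrow{\ a\ }A,$$
*with $\nu$ finite and surjective, $s$ surjective, and $a$ finite. On $X'$ the representation $\rho$ factors through $\pi_1(T)$, with image of finite index in $D$.*

*Moreover, there are holomorphic one-forms $\lambda_1,\dots,\lambda_m$ on $A$ whose primitive $F:\widetilde T\to\mathbb C^m$ has the following properties.*

1. *Each $u_\sigma$ descends to a continuous equivariant map on $T_\rho$. Its lift to $\widetilde T$ is locally constant on the fibres of $F$.*
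2. *For some finite direct sum $\tau$ of members of $\mathcal R$, there is a continuous exhaustion $\varphi$ of $T_\tau$ such that $\varphi-|F|^2$ is psh on $\widetilde T$.*
3. *$T_\rho$ has no compact subvariety of positive dimension.*

*Proof.* **Choice of $\tau$.** Closed analytic subsets of $\mathbb P(TX)$ satisfy the descending chain condition. So there are finitely many $\sigma_i\in\mathcal R$ with
$$\bigcap_i\mathcal N_{\sigma_i}=\bigcap_{\sigma\in\mathcal R}\mathcal N_\sigma .$$
Put $\tau=\bigoplus\sigma_i$ and $u_\tau=(u_{\sigma_i})_i$. From now on $m$, $u_j$, $e_j$ and $\Xi$ refer to $u_\tau$. Its cone $\mathcal N_\tau$ is the intersection above.

**The spectral covering.** Consider the tuples $(\eta_1,\dots,\eta_m)\in(T^*X)^{\oplus m}$ whose elementary symmetric functions are the $e_j$. They form an analytic set that is finite and surjective over $X$. Let $X''$ be the normalization of a component dominating $X$. The tautological sections $\eta_j$ give holomorphic one-forms on a Kähler resolution of $X''$.

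Let $A$ be the quotient of the Albanese torus of this resolution by the largest subtorus on which all the $\eta_j$ vanish. The $\eta_j$ come from forms $\lambda_j$ on $A$, and $\lambda=(\lambda_j)$ vanishes on no nontrivial subtorus. The universal property of the Albanese map gives:

(∗) If $E$ is a Kähler manifold and $h:E\to A$ satisfies $h^*\lambda=0$, then $h$ is constant.

Apply (∗) to resolutions of the components of the exceptional fibres. It shows that the map to $A$ descends to $a:X''\to A$.

The equality $\eta_j=a^*\lambda_j$ holds after pullback to any manifold mapping to $X''$, since such a map lifts locally to the resolution on a dense open set. As $\mathcal N_\tau\subset\mathcal N_\sigma$, Lemma 4.2 gives:

(∗∗) Every $u_\sigma$ is constant on each connected locally analytic subset of $X''_\rho$ along which $a^*\lambda$ vanishes.

**Construction of $T$.** Let $E$ be a connected component of a fibre of $X''\to A$. By (∗∗), each group $\sigma(\pi_1E)$ fixes a point of $\mathcal B_\sigma$, so it is finite. By Lemma 4.1, the finitely generated group $\rho(\pi_1E)$ is torsion. By (F1) it is finite.

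Lemma 2.2 therefore applies to $X''_\rho\to A$. It yields $X'=X''_\rho/D_0$ and $T$. The image of $\pi_1(X')$ has finite index in $D$ because $X'\to X$ is finite and surjective. The map $X''_\rho\to T_\rho$ is proper with connected fibres, so (∗∗) proves (1).

**Proof of (2).** Fix $P\in\prod_i\mathcal B_{\sigma_i}$ and put $\varphi=2\,d(u_\tau,P)^2$. This is an exhaustion of $T_\tau$, because $T$ is compact and $\tau(D)$ acts properly.

By the CAT(0) inequality, $d(y,P)^2-|y|^2$ is convex on each apartment. Hence $\varphi-2\sum u_j^2$ is locally psh on $X_\rho$ away from $\Xi$. Where $X''\to X$ is étale, the $u_j$ agree with the $\operatorname{Re}F_j$ up to order and additive constants. So $2\sum u_j^2-|F|^2$ is pluriharmonic there, and $\varphi-|F|^2$ is psh.

Removability of $\Xi$ and (F4) show that $\varphi-|F|^2$ is psh on all of $X''_\rho$, for each local branch of $F$. Outside a nowhere dense analytic subset of $T$, the map $s$ has local sections. A second use of (F4) proves (2).

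**Proof of (3).** A compact subvariety of $T_\rho$ is finite over $A$, so it has a Kähler resolution $E$. The psh function $\varphi$ is constant on $E$. By (2), $-|F|^2$ is then locally psh on $E$, so $\lambda$ pulls back to zero. By (∗), $E$ is a point. ∎

## 5. Proof of Theorem D

Lemma 2.1 gives (1)⇒(2). Assume (2), and take the data of Proposition 4.3.

Call a subvariety $W\subset T$ *degenerate* if the forms $\lambda_j$ fail to span its cotangent space at a general point.

**Step 1. If a closed analytic set $Z\subset T$ contains no degenerate subvariety, then $F$ has discrete fibres on the preimage of $Z$.**

Otherwise $F$ is constant along a nonconstant holomorphic disc over $Z$. Let $W\subset Z$ be the smallest closed analytic set containing the image of this disc. It is irreducible. As $W$ is not degenerate, the local branches of $F$ are immersions on $W$ outside a proper closed analytic subset. The disc is not contained in that subset, which is a contradiction.

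In Steps 2–4 we show that $T$ has no degenerate subvariety. Suppose it has one, and let $T_1$ be the normalization of one of minimal dimension. By Step 1:

(†) $F$ has discrete fibres over every proper closed analytic subset of $T_1$.

**Step 2. The connectedness theorem applies to $T_1$.**

Let $r<\dim T_1$ be the generic rank of the $\lambda_j$ on $T_1$. Number them so that $\lambda_1,\dots,\lambda_r$ are generically independent, and write
$$\lambda_j=\sum_{i\le r}c_{ji}\lambda_i$$
with meromorphic coefficients. The $\lambda_j$ are closed. Differentiating and taking wedge products gives $dc_{ji}\wedge\lambda_1\wedge\dots\wedge\lambda_r=0$.

So near a general point, $F$ and all the $c_{ji}$ are constant along the positive-dimensional fibres of $F'=(F_1,\dots,F_r)$. If some $c_{ji}$ were nonconstant, the closure of one of its level sets would contradict (†). Hence the $c_{ji}$ are constants, and $F$ and $F'$ have the same fibres on $\widetilde T_1$.

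The locus where $T_1$ is singular or $F'$ is not a submersion lies in a proper closed analytic subset. By (†) and Proposition 3.1, the map $F':\widetilde T_1\to\mathbb C^r$ is open and surjective with connected fibres.

**Step 3. The group $\rho(\pi_1T_1)$ is virtually free abelian.**

Put $\Pi=\pi_1(T_1)$, and let $\ell:\Pi\to\mathbb C^r$ be the period homomorphism of $F'$. By Step 2 and Proposition 4.3(1), we have $u_\sigma=h_\sigma\circ F'$ for a continuous map $h_\sigma:\mathbb C^r\to\mathcal B_\sigma$. Equivariance gives
$$\sigma(\gamma)\,h_\sigma(0)=h_\sigma(\ell(\gamma)).$$
Since $\sigma(D)$ acts properly,
$$\{\sigma(\gamma):\gamma\in\Pi,\ |\ell(\gamma)|\le C\}\quad\text{is finite for every }C. \tag{5.1}$$

In particular, $\sigma([\Pi,\Pi])$ is finite. Thus
$$L_\sigma=\{\gamma\in\Pi:\sigma(\gamma)\text{ has finite order}\}$$
is a normal subgroup with free abelian quotient. By Lemma 4.1, $L=\bigcap_\sigma L_\sigma$ is the set of $\gamma$ for which $\rho(\gamma)$ has finite order. Write
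$$\chi_\sigma:\Pi\to\Pi/L_\sigma,\qquad \chi:\Pi\to\Pi/L\cong\mathbb Z^k$$
for the quotient maps.

Extend $\ell$, $\chi_\sigma$ and $\chi$ linearly to $H_1(T_1,\mathbb R)$. Every vector lies within a fixed distance of an integral class. By (5.1), $\chi_\sigma$ is therefore bounded on the subspace $\ker\ell$, and so vanishes there. The kernels of the $\chi_\sigma$ are rational subspaces with intersection $\ker\chi$. Hence $\chi=\beta\circ\ell$ for a real linear map $\beta:\mathbb C^r\to\mathbb R^k$.

Put $v=\beta\circ F'$. Since $v(\gamma x)=v(x)+\chi(\gamma)$, it induces a proper map
$$v:\widetilde T_1/L\to\mathbb R^k.$$
The set $F'^{-1}(\ker\beta)\subset\widetilde T_1$ is nonempty and connected by Step 2. The group $L$ acts properly discontinuously and cocompactly on this locally compact space, so $L$ is finitely generated. By (F1), the torsion group $\rho(L)$ is finite.

By residual finiteness, $\rho(\Pi)$ has a subgroup of finite index meeting $\rho(L)$ trivially. This subgroup embeds in $\mathbb Z^k$. Let $T_2\to T_1$ be the corresponding finite étale cover. Then $\rho(\pi_1T_2)$ is free abelian, and $v$ is proper on $(T_2)_\rho$.

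**Step 4. Contradiction.**

Let $Y$ be a Kähler resolution of a component of $X'\times_TT_2$ dominating $T_2$. The map $Y\to X$ is generically finite onto its image, and $\rho(\pi_1Y)$ is free abelian. By hypothesis (2) and Lemma 2.1, $(T_2)_\rho$ is holomorphically convex. It maps to $T_\rho$ with discrete fibres, so it is Stein by Proposition 4.3(3) and (F3).

A strictly psh function on $(T_2)_\rho$ attains a maximum on the nonempty compact set $v^{-1}(0)$. Through the maximum point passes a positive-dimensional germ of a fibre of $F'$, and this germ lies in $v^{-1}(0)$. This contradicts the maximum principle.

So $T$ has no degenerate subvariety. By Step 1, $F$ has discrete fibres on $\widetilde T$.

**Step 5. A strictly psh exhaustion.**

Each $x\in T$ has a neighbourhood $U$ on which a branch of $F$ is a proper map to a ball $B\subset\mathbb C^m$. Taking $U$ small, we also have a holomorphic embedding $z$ of $U$ as a locally closed subspace of a unit ball. Choose $\theta\in C_c^\infty(B)$ with $\theta\geq0$ and $\theta(F(x))>0$. The function
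$$\psi_x=\theta(F)^2|z|^2$$
has compact support in $U$. Extend it by zero to $T$.

For $|z|<1$, the Levi form of $\theta(w)^2|z|^2$ on a vector $(\xi,\zeta)$ is at least
$$\tfrac12\theta(w)^2|\zeta|^2-C|\xi|^2$$
for a constant $C$, by the Cauchy–Schwarz inequality. So for $C_x>C$, the function $C_x|F|^2+\psi_x$ is psh on $\widetilde T$ and strictly psh over a neighbourhood of $x$. The choice of branch is irrelevant, since it changes $|F|^2$ by a pluriharmonic function.

Cover $T$ by finitely many of these neighbourhoods and add the functions. We obtain $C_0>0$ and a continuous function $\psi$ on $T$ such that $C_0|F|^2+\psi$ is strictly psh. By Proposition 4.3(2), $C_0\varphi+\psi$ is a strictly psh exhaustion of $T_\tau$.

By (F3), $T_\tau$ and its covering $T_\rho$ are Stein. Lemma 2.1 shows that $\rho$ is convex on $X'$, and then on $X$. ∎

**Corollary 5.1.** *A Galois covering of a compact Kähler surface whose group is linear in positive characteristic is holomorphically convex, provided it does not have two ends.*

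*Proof.* Condition (2) of Theorem D is automatic when $\dim Y\le1$. If $\dim Y=2$, then $\rho(\pi_1Y)$ has finite index in $\rho(\pi_1X)$, so it is not $\mathbb Z$. Abelian coverings of compact Kähler surfaces without two ends are holomorphically convex [Liu, §2.2]. ∎

## 6. Proof of Theorem A

We use Faltings' theorem in the following form [Fa]. Let $A$ be an abelian variety over a field $k_0$ finitely generated over $\mathbb Q$, and let $\mathcal G=\operatorname{Gal}(\bar k_0/k_0)$. Then the rational Tate module $V_pA$ is a semisimple $\mathcal G$-module, and
$$\operatorname{End}_{\mathcal G}(V_pA)=\operatorname{End}_{k_0}(A)\otimes\mathbb Q_p .$$

Put $\Gamma=\pi_1(X)$, and let $\rho:\Gamma\to\Gamma/H_{N,p}$ be the quotient map.

**Lemma 6.1.** *There are a power $q$ of $p$ and finitely many representations $\theta_j:\Gamma\to\mathrm{GL}_N(\mathbb F_q[[t]])$ such that $H_{N,p}=\bigcap_j\ker\theta_j$. In particular, $\Gamma/H_{N,p}$ is linear in characteristic $p$.*

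*Proof.* Let $R_j$ be the coordinate rings of the reduced irreducible components of the affine $\mathbb F_p$-scheme $\operatorname{Hom}(\Gamma,\mathrm{GL}_N)$. Every representation of rank $N$ over a field of characteristic $p$ is a specialization of a tautological representation $\Gamma\to\mathrm{GL}_N(R_j)$. It therefore suffices to embed each $R_j$ in some $\mathbb F_q[[t]]$.

Complete $R_j$ at a smooth closed point, with regular parameters $x_1,\dots,x_d\in R_j$, where $d=\dim R_j$. This gives $R_j\subset\mathbb F_q[[x_1,\dots,x_d]]$. Substitute algebraically independent elements of $t\,\mathbb F_q[[t]]$ for the $x_i$. The image of $R_j$ has transcendence degree $d$, so the substitution is injective on $R_j$. Finally, enlarge $q$ so that it serves for all $j$. ∎

Let $\mu:X^\sharp\to X$ be a resolution with $X^\sharp$ projective. By Lemma 2.1, Theorem D and (F5), Theorem A follows from the next proposition.

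**Proposition 6.2.** *Let $f:Y\to X^\sharp$ be a morphism from a projective manifold such that $\rho(\pi_1Y)$ is free abelian. There is a morphism $b$ from $Y$ to an abelian variety such that $b_*$ and $\rho$ have the same kernel on $\pi_1(Y)$. In particular, $Y_\rho$ is holomorphically convex.*

*Proof.* **The Galois action.** Since $X$ is normal, $\mu_*:\pi_1(X^\sharp)\to\Gamma$ is surjective. Its kernel is normally generated by the fundamental groups of the fibres of $\mu$. Indeed, a covering that is trivial on every fibre is trivial near every fibre, and so descends to $X$. As $\Gamma$ is finitely presented, finitely many fibres $E_i$ suffice.

Put $A=\operatorname{Alb}(Y)$. Choose a finitely generated field $k_0\subset\mathbb C$ over which $X^\sharp$, $Y$, $f$, the $E_i$, the Albanese map and base points are defined.

By the Riemann existence theorem, the profinite completions of $\pi_1(Y)$ and $\pi_1(X^\sharp)$ are the geometric étale fundamental groups. The group $\mathcal G$ acts on both, compatibly with $f$. It preserves the closed normal subgroup generated by the $\pi_1(E_i)$. We obtain a $\mathcal G$-equivariant homomorphism
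$$\widehat{\pi_1(Y)}\longrightarrow\widehat\Gamma .$$

**A Galois-stable subspace.** Put $\Lambda=H_1(Y,\mathbb Z)/\text{torsion}$. By hypothesis, $\rho$ factors through $\Lambda$ on $\pi_1(Y)$. Let $L\subset\Lambda$ be its kernel, so that $\Lambda/L$ is torsion free.

Let $\mathcal C$ be the set of all continuous homomorphisms $\widehat\Gamma\to\mathrm{GL}_N(\mathbb F_q[[t]])$. It contains the $\theta_j$, and $\mathcal G$ permutes it. Every $\theta\in\mathcal C$ kills $H_{N,p}$. By continuity, its pullback to $\widehat{\pi_1(Y)}$ factors through
$$\widehat\Lambda=\prod_{l\text{ prime}}\Lambda\otimes\mathbb Z_l$$
and kills $L$.

Let $J\subset\widehat\Lambda$ be the intersection of the kernels of these pullbacks. It is a closed $\mathcal G$-stable subgroup, so $J=\prod_lJ_l$ with $J_l\subset\Lambda\otimes\mathbb Z_l$. Thus
$$U=J_p\otimes_{\mathbb Z_p}\mathbb Q_p\ \subset\ \Lambda\otimes\mathbb Q_p=V_pA$$
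is a $\mathcal G$-stable subspace. We claim that
$$U\cap\Lambda=L. \tag{6.1}$$

The inclusion $L\subset U$ follows from $L\subset J$. Conversely, let $\gamma\in U\cap\Lambda$. Since $\Lambda/L$ is torsion free, we may replace $\gamma$ by a nonzero multiple and assume that its $p$-component lies in $J_p$. Then $\theta_j(\gamma)$ lies in the image of $\prod_{l\ne p}\Lambda\otimes\mathbb Z_l$. This image is finite, because $\mathrm{GL}_N(\mathbb F_q[[t]])$ has an open pro-$p$ subgroup. So every $\theta_j(\gamma)$ has finite order. By Lemma 6.1, so does $\rho(\gamma)$. Hence $\gamma\in L$, which proves (6.1).

**Endomorphisms.** By Faltings' theorem, $U=\ker\varepsilon$ for some $\varepsilon\in\operatorname{End}(A)\otimes\mathbb Q_p$. Write
$$\varepsilon=\sum_{i=1}^n c_i\varepsilon_i,$$
with $\varepsilon_i\in\operatorname{End}(A)$ and with $c_i\in\mathbb Q_p$ linearly independent over $\mathbb Q$.

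For $\gamma\in\Lambda$, each $\varepsilon_i\gamma$ lies in $\Lambda$. Therefore $\varepsilon\gamma=0$ if and only if every $\varepsilon_i\gamma=0$. By (6.1), $L=\bigcap_i\ker(\varepsilon_i|_\Lambda)$. So
$$b=(\varepsilon_1,\dots,\varepsilon_n)\circ\operatorname{alb}_Y:Y\to A^n$$
has the required kernel. The universal covering of $A^n$ is Stein, and Lemma 2.1 finishes the proof. ∎

## 7. Proofs of Theorems B and C

### Proof of Theorem B

We may replace $X$ by a finite étale Galois cover. Indeed, a subgroup $H$ that works for the cover has finitely many conjugates in $\pi_1(X)$, and their intersection works for $X$ by Lemma 2.1(b).

So assume that $K$ is algebraically closed and that the Zariski closure $G$ of the image of $\rho$ is connected. Let $\rho_1$ be the induced representation in the semisimple group
$$G_1=G/\operatorname{Rad}G\subset\mathrm{GL}_{N_1}.$$
Let $\mu:X^\sharp\to X$ be a Kähler resolution. Apply Proposition 4.3 to $\rho_1$ on $X^\sharp$, obtaining $\nu:X'\to X^\sharp$ and $s:X'\to T$.

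**Step 1. $T$ is Moishezon.**

A Kähler resolution $T^\sharp$ of $T$ is generically finite over a subvariety of a torus, so $\kappa(T^\sharp)\ge0$. Choose it so that its Iitaka fibration is holomorphic [Ue]. A sufficiently general fibre $E$ has $\kappa(E)=0$ and is generically finite onto its image in $T$.

The Albanese map of a Kähler manifold of Kodaira dimension zero is surjective with connected fibres ([Kaw, Theorem 24]; [Cam, Theorem 5.1 and Proposition 5.3]). For $E$ it is also generically finite, so $E$ is bimeromorphic to a torus.

Thus $\rho_1(\pi_1E)$ is abelian. It is normal in $\rho_1(\pi_1T^\sharp)$, which is Zariski dense in $G_1$. Since $G_1$ is semisimple, $\rho_1(\pi_1E)$ is finite. By Proposition 4.3(3), $E$ is a point. So $T^\sharp$ is of general type, and $T$ is Moishezon.

**Step 2. On a finite étale cover of $X$, the representation $\rho_1$ comes from a normal Moishezon variety.**

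Let $d=\deg\nu$. Define a holomorphic map
$$c:X^\sharp\to\operatorname{Sym}^dT,\qquad c(x)=\sum_{\nu(x')=x}s(x'),$$
counting multiplicities. Let $E\subset X^\sharp$ be a connected closed analytic set. Then $c(E)$ is a point exactly when $s(\nu^{-1}E)$ is finite. We claim that this holds exactly when the connected components $\widetilde E$ of the preimage of $E$ in $X^\sharp_{\rho_1}$ are compact.

If they are compact, so are their preimages in $X'_{\rho_1}$. These have finite image in $T_{\rho_1}$ by Proposition 4.3(3). Hence the compact analytic set $s(\nu^{-1}E)$ is countable, and so finite.

Conversely, suppose $s(\nu^{-1}E)$ is finite. A connected component of the preimage of $\widetilde E$ in $X'_{\rho_1}$ lies in a fibre of the proper map to $T_{\rho_1}$, so it is compact. It maps onto $\widetilde E$, because $X'_{\rho_1}\to X^\sharp_{\rho_1}$ is finite and open. This proves the claim.

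By the claim, $c$ contracts the fibres of $\mu$, so it descends to $X$. The claim also shows that the fibres of $X_{\rho_1}\to\operatorname{Sym}^dT$ have compact connected components. Apply Lemma 2.2 and replace $X$ by the resulting cover. We obtain a map $X\to S$ such that $\rho_1$ factors through $\pi_1(S)$. The variety $S$ is normal and finite over $\operatorname{Sym}^dT$, hence Moishezon.

By Theorem A and Lemma 2.1, the homomorphism
$$\tau_1:\pi_1(X)\to\pi_1(S)/H_{N_1,p}$$
is convex. Its image is residually finite, and $\ker\tau_1\subset\ker\rho_1$.

**Step 3. The abelian part.**

Let $B\subset\operatorname{Alb}(X^\sharp)$ be the sum of the images of the tori $\operatorname{Alb}(E)$, where $E$ runs over Kähler resolutions of components of fibres of $\mu$. The Albanese map induces
$$\alpha:X\to\operatorname{Alb}(X^\sharp)/B.$$
The surjection $H_1(X^\sharp,\mathbb Q)\to H_1(X,\mathbb Q)$ kills $H_1(B,\mathbb Q)$. So $\alpha_*$ is injective on $H_1(X,\mathbb Q)$. Every element of $\pi_1(X)$ killed by $\alpha_*$ therefore has a positive power in the commutator subgroup.

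By Lemma 2.1, $\tau=(\tau_1,\alpha_*)$ is convex. Every element of $\rho(\ker\tau)$ has a positive power in $\operatorname{Rad}G\cap[G,G]$. This group is virtually unipotent, and hence torsion in characteristic $p$. By (F1), $\rho(\ker\tau)$ is locally finite. Lemma 2.3 shows that $H=\ker\tau\cap\ker\rho$ has the required properties.

If $\ker\rho$ is finite, then $\widetilde X\to\widetilde X/H$ is finite, so $\widetilde X$ is holomorphically convex. ∎

### Proof of Theorem C

We use the following theorem [CCE, Théorème 3 of the arXiv version]. For a Kähler manifold $X$, the intersection of the kernels of all representations $\pi_1(X)\to\mathrm{GL}_n(\mathcal A)$, with $\mathcal A$ a commutative $\mathbb C$-algebra, defines a holomorphically convex covering. Its Galois group is linear over the coordinate ring of the representation scheme, so it is residually finite.

We may assume that $R$ is finitely generated over $\mathbb Z$. By primary decomposition, $R$ embeds in a finite product of Artinian local rings $R_i$ with finitely generated residue fields $K_i$. Let $\rho_i$ and $\bar\rho_i$ be the induced representations over $R_i$ and $K_i$.

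If $\operatorname{char}K_i=0$, then $R_i$ is finite-dimensional over a coefficient field, and this field embeds in $\mathbb C$. The quoted theorem gives a convex homomorphism $\tau_i$ with residually finite image and $\ker\tau_i\subset\ker\rho_i$.

If $\operatorname{char}K_i=p>0$, then Theorem B gives a convex homomorphism $\tau_i$ with residually finite image and $\ker\tau_i\subset\ker\bar\rho_i$. The kernel of $\mathrm{GL}_N(R_i)\to\mathrm{GL}_N(K_i)$ has a finite filtration with abelian quotients killed by $p$. It is therefore locally finite.

Thus $\tau=(\tau_i)_i$ is convex by Lemma 2.1, and $\rho(\ker\tau)$ is locally finite. By Lemma 2.3 we may take $H=\ker\tau\cap\ker\rho$. ∎
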